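\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Or}{\mathrm{O}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

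\begin{document}

\title[Low-lying zeros and the Tate conjecture]{Low-lying zeros and the Tate conjecture for random hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Katz--Sarnak one-level density law for smooth hypersurfaces of any even dimension over $\FF_q$, with the degree tending to infinity \emph{before} $q$, and for test functions of arbitrarily large Fourier support. Consequently, over any fixed and sufficiently large finite field, nearly half of the smooth hypersurfaces of large degree have no primitive Tate class, and so satisfy the Tate conjecture. The geometric input is a vanishing theorem for hook-shaped local systems on spaces of smooth hypersurfaces. It holds in every positive characteristic, in a range of degrees proportional to the dimension of the space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

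Howe \cite{H1,H2} interprets the stabilization of local systems on configuration spaces, and on spaces of smooth hypersurfaces, as the convergence of random variables. For hypersurfaces over $\FF_q$, each \emph{fixed} symmetric function of the Frobenius eigenvalues has a limiting average as the degree grows, and these limits approach those of random matrix theory as $q\to\infty$ \cite{H3}. A fixed symmetric function cannot detect an individual eigenvalue. For that one needs representations whose size is a large multiple of the Betti number. In this paper we control enough of these representations to determine the density of eigenvalues near the central point, and hence the distribution of the number of Tate classes.

\subsection{Low-lying zeros}
Fix an even integer $n\ge2$. Let $V_d$ be the space of forms of degree $d$ on $\PP^{n+1}$, and let $U\subset V_d$ be the locus of $f$ defining a smooth hypersurface $X_f$. The groups $H^n_{\rm prim}(X_f,\Ql(n/2))$ form an orthogonal local system $\Hc$ on $U$ of rank $\mu\sim d^{n+1}$. For $f\in U(\FF_q)$, the eigenvalues of Frobenius on $\Hc_f$ are the eigenvalues $e^{2\pi i\theta_j}$ of a real orthogonal matrix $\Theta_f$. For a Schwartz function $\psi$, put
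\[ D_\psi(f)=\sum_{j=1}^\mu\sum_{k\in\ZZ}\psi\big(\mu(\theta_j+k)\big). \]
We write $\EE$ and $\Pr$ for the uniform measure on $U(\FF_q)$.

\begin{maintheorem}\label{thm:A}
Let $n\geq 2$ be even, and let $\psi$ be an even Schwartz function whose Fourier transform has compact support. Then, with $q$ ranging over all prime powers,
\[ \lim_{q\to\infty}\limsup_{d\to\infty}\left|\EE[D_\psi]-\int_{\mathbb R}\psi(x)\,dx-\tfrac12\psi(0)\right|=0. \]
\end{maintheorem}

\subsection{Tate classes}
Let $\rk(f)$ be the multiplicity of $1$ as an eigenvalue of $\Theta_f$, so that the zeta function of $X_f$ has a pole of order $1+\rk(f)$ at $q^{-n/2}$. If $\rk(f)=0$, then the powers of the hyperplane class account for all Tate classes and for the orders of all the corresponding poles. The Tate conjecture then holds for $X_f/\FF_q$ in every codimension.

\begin{maincorollary}\label{cor:B}
Let $n\ge2$ be even and $\eta>0$. There is a $q_0(n,\eta)$ such that, for every prime power $q\ge q_0$ and all sufficiently large $d$, each of
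\[ \Pr[\rk=0],\qquad \Pr[\rk=1],\qquad \EE[\rk] \]
is within $\eta$ of $1/2$. In particular, the Tate conjecture holds for a proportion at least $1/2-\eta$ of the smooth hypersurfaces of dimension $n$ and degree $d$ over $\FF_q$.
\end{maincorollary}

\subsection{Vanishing for hook local systems}
For a form $g$ of degree $d$ defining a smooth hypersurface in a fixed hyperplane $\PP^n\subset\PP^{n+1}$, let $U(g)\subset U$ be the locus of $f$ restricting to $g$.

\begin{maintheorem}\label{thm:C}
Let $n\geq 2$ be even and $\delta>0$. There are $c>0$ and $d_0$, depending only on $n$ and $\delta$, such that over any algebraically closed field of positive characteristic, for all $d\ge d_0$ and all $g$,
\[ H^i\big(U(g),\Sym^a\Hc\otimes\wedge^b\Hc\big)=0\qquad\text{for } a\ge0,\quad b\ge\delta\mu,\quad i<c\mu. \]
\end{maintheorem}

\begin{remark}
With the limits in the opposite order, Theorem \ref{thm:A} follows from Deligne's equidistribution theorem and the work of Katz--Sarnak \cite{KS}. For fixed $q$, Howe's results \cite{H2,H3} rest on Poonen's sieve \cite{Po}; for cohomological versions with a fixed local system see Das--Howe \cite{DH}. The closest analog of Theorem \ref{thm:A} that we know is Wang's theorem \cite{Wa} on quadratic $L$-functions over $\FF_q(t)$. It uses the computation of stable cohomology in \cite{BDPW} and the uniform stability theorem of \cite{MPPRW}, which concern braid groups. We follow these papers in playing a linear vanishing range against an exponential bound for the remaining cohomology. However, Theorem \ref{thm:C} does not cover hooks with short legs, and we treat those probabilistically.
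\end{remark}

\begin{remark}
We do not treat odd $n$: Step 2 in Section \ref{sec:vanishing} fails for symplectic groups, because powers of the symplectic form are invariant. We also do not prove that the extra class is algebraic when $\rk(f)=1$, or that $\eta$ can be taken to be $0$ for a fixed $q$.
\end{remark}

\subsection{Sketch of proofs}
The cohomology in Theorem \ref{thm:C} is local cohomology at the cone $\{g=0\}$. By a local Lefschetz theorem, it vanishes below degree $k$ if the same holds at all other points of a $k$-dimensional germ through the cone. Using this three times, we reach hypersurfaces with many small singular points, each acting without invariants on the local system. These points can be deformed independently of the other singularities, and the K\"unneth formula finishes the proof.

The trace of $\Theta_f^m$ is, up to explicit terms, an alternating sum of hook characters. Theorem \ref{thm:C} and Dwork theory show that the hooks with long legs have negligible average. After smoothing in $m$, the hooks with short legs sum to $\delta^2$ times an integral of ratios of $L$-functions. We bound this integral in $L^1$ using large deviation estimates for the traces.

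\subsection{Outline}
Section \ref{sec:local} collects the local tools, and Section \ref{sec:vanishing} proves Theorem \ref{thm:C}. In Section \ref{sec:dwork} we deduce a bound for averages. Section \ref{sec:ld} contains the large deviation estimates. We prove Theorem \ref{thm:A} and Corollary \ref{cor:B} in Section \ref{sec:proof}.

\subsection{Notation}
We put $\nu=n+1$ and write $p$ for the characteristic. The letters $C,c$ denote positive constants, which may change from line to line and depend only on $n$ unless we say otherwise. The degree $d$ is always large in terms of all fixed parameters. We write $p_m,e_b,h_a$ for the power sum, elementary and complete symmetric functions of the eigenvalues of $\Theta_f$, and
\[ L(u)=\det(1-u\Theta_f),\qquad \varepsilon=\det(-\Theta_f)=(-1)^{\rk(f)}. \]
A \emph{constituent} of a local system is an irreducible subquotient.

\section{Local systems near a singular hypersurface}\label{sec:local}

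In this section and the next we work over an algebraically closed field $\Omega$. Let $\Pc_a\subset\Omega[x]=\Omega[x_0,\dots,x_n]$ be the polynomials of degree less than $a$. Then $U(g)$ is open in $B=g+\Pc_d$. Every member of $B$ is smooth along the hyperplane at infinity, so has isolated singularities. For a geometric point $w$ of $B$, let $B_w$ be the strict localization and $U_w\subset B_w$ the preimage of $U(g)$. We enlarge $\Omega$ whenever needed to make $w$ a closed point; this does not change $H^*(U_w,-)$. Let $S$ be the strict localization of $\mathbb A^k$ at $0$.

\subsection{A Lefschetz lemma}
The following uses the graph construction familiar from Deligne's proof of the Fulton--Hansen theorem.

\begin{lemma}\label{lem:lef}
Let $\Wc$ be a local system on $U_w$ and $\gamma:S\to B_w$ a local morphism. If $H^{i}(U_{\gamma(s)},\Wc)=0$ for $i<k$ and all geometric points $s\ne0$ of $S$, then $H^i(U_w,\Wc)=0$ for $i<k$.
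\end{lemma}
\begin{proof}
Let $j:U_w\to B_w$ be the inclusion and $\mathcal K=\gamma^*Rj_*\Wc$. The pullback of $Rj_*\Wc$ to the strict localization of $\mathbb A^k\times B$ lies in ${}^pD^{\ge k+\dim B}$. The graph of $\gamma$ is cut out by $\dim B$ equations, and by Artin vanishing each equation lowers the bound by at most one. So $\mathcal K\in{}^pD^{\ge k}$, and $H^i_{\{0\}}(S,\mathcal K)=0$ for $i<k$. The hypothesis gives $H^i(S\setminus0,\mathcal K)=0$ for $i<k$.
\end{proof}

\subsection{Deforming singular points}
A \emph{$K$-point} of $w$ is a point of multiplicity $K\geq 2$ whose tangent cone is a smooth hypersurface in $\PP^n$. Let $\Ac(w)$ be the ideal generated by $\nu$ general linear combinations of $w,\partial_0w,\dots,\partial_nw$. For a singular point $x$ of $w$, let $\tau_x$ be the colength of $\Ac(w)$ at $x$. This is the multiplicity of the ideal $(w,\partial w)$, so $(K-1)^\nu\le\tau_x\le K^\nu$ at a $K$-point. By B\'ezout, $\sum_x\tau_x\le d^\nu$. If $f$ is the universal polynomial over $B_w$, the part of $V(\Ac(f))$ through $x$ is finite flat of degree $\tau_x$. So, for any generization of $w$, the singular points specializing to $x$ have total $\tau$ at most $\tau_x$.

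We will use Tougeron's lemma in the following form. Let $A$ be a henselian local ring, $f$ an element of the henselization of $A[x]$ at a singular point of the special fiber of $\{f=0\}$, and $\mathfrak n$ the maximal ideal there. Then
\begin{equation}\label{eq:toug}
u\in\mathfrak n\,(f,\partial f)^2\quad\Longrightarrow\quad \{f+u=0\}\cong\{f=0\}\ \text{ over }A.
\end{equation}
Indeed, after absorbing a multiple of $f$ into a unit, Hensel's lemma solves $f(x+\xi)=f+u$ with $\xi_i=\sum_j y_{ij}\partial_jf$ and $y_{ij}\in\mathfrak n$.

Suppose $\phi_0,\dots,\phi_n$ have degree $r$ and their leading forms are a regular sequence. The polynomial ring is free over the subring generated by these forms, with basis in degrees at most $\nu(r-1)$. Hence
\begin{equation}\label{eq:grid}
\text{every form of degree}\ge(K+n)r\text{ is a leading form of the ideal }(\phi)^K.
\end{equation}
This applies to the ideal of a \emph{grid of side $r$}, that is, a product of $\nu$ subsets of $\Omega$ of size $r$.

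\begin{lemma}\label{lem:plant}
Let $z_1,\dots,z_t$ be $K$-points of $w$, and let $\mathfrak b$ be an ideal of finite colength such that $\Pc_d$ surjects onto $\Omega[x]/\mathfrak b\oplus\bigoplus_j\Omega[x]/\mf_{z_j}^{K+1}$. Let $\Gamma$ be a grid of side $r'\ge0$, let $K'\geq 2$, and suppose $K\ge(K'+\nu+2)r'$. Then there are linear forms $\lambda_j$ on $\mathbb A^k$ and a local morphism $\gamma:S\to B_w$ with $\gamma\equiv w \bmod\mathfrak b$, such that for each $s\ne0$:
\begin{enumerate}
\item fewer than $k$ of the $\lambda_j(s)$ vanish;
\item if $\lambda_j(s)\ne0$, the singular points of $\gamma(s)$ specializing to $z_j$ are exactly the points of $z_j+\lambda_j(s)\Gamma$, and they are $K'$-points.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the $\lambda_j$ evaluate a polynomial of degree less than $k$ at $t$ distinct points. This gives (1). Let $\mathfrak a$ be the $K'$-th power of the ideal of $\Gamma$. By \eqref{eq:grid}, there is $G_j\in\mathfrak a$ of degree $K$ whose leading form is the initial form of $w$ at $z_j$. The space $\mathfrak a\cap\Pc_K$ separates first-order jets at each point off $\Gamma$, and gives all initial forms of degree $K'$ at each point of $\Gamma$. So a general such $G_j$ has $K'$-points along $\Gamma$ and no other singular point.

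Let $\mathfrak a^+\subset\Omega[x,\lambda]$ be the part of the homogenization of $\mathfrak a$ in degrees greater than $K$. The quotient by $\mathfrak a^+$ is finite over $\Omega[\lambda]$, with fiber $\Omega[x]/(x)^{K+1}$ at $\lambda=0$. By Nakayama's lemma we can choose $\gamma\equiv w\bmod\mathfrak b$ with $\gamma(0)=w$ and
\[ \gamma(s)(z_j+x)\equiv\lambda_j^KG_j(x/\lambda_j)\pmod{\mathfrak a^+(x,\lambda_j)}\qquad\text{for all }j. \]
Thus $\lambda_j^{-K}\gamma(s)(z_j+\lambda_jx)\equiv G_j \bmod\lambda_j\mathfrak a$. Let $z_j+x$ be a singular point specializing to $z_j$, and choose a valuation realizing the specialization. If $|x|>|\lambda_j|$, the direction of $x$ reduces to a singular point of the tangent cone, which is impossible. So $x/\lambda_j$ reduces to a point $y\in\Gamma$. The same argument with the tangent cone of $G_j$ at $y$ gives $x/\lambda_j=y$.
\end{proof}

\begin{remark}\label{rem:indep}
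Homogenization and Nakayama's lemma also give the following. Suppose a space of polynomials surjects onto $\bigoplus_j\Omega[x]/\mf_{z_j}^a$, and every form of degree $a$ is a leading form of each of the ideals $\mathfrak c_j$. Then at each $s$ this space surjects onto $\bigoplus_{\lambda_j\ne0}\Omega[x]/\mathfrak c_j((x-z_j)/\lambda_j)$.
\end{remark}

\subsection{Local monodromy}
For a singular point $x$ of $w$, let $S_x$ be the henselian base of its miniversal deformation \cite{El}, and let $U_x\subset S_x$ be the locus of smooth fibers. For isolated singularities, vanishing cycles over an arbitrary base are constructible and commute with base change \cite{La,Or}. They define a local system $\Phi_x$ on $U_x$. After pullback along any classifying maps $B_w\to S_x$, there is a map $\Hc\to\bigoplus_x\Phi_x$ on $U_w$ with constant kernel and cokernel. Thus
\begin{equation}\label{eq:phi}
\Hc\text{ and }\textstyle\bigoplus_x\Phi_x\text{ have the same nontrivial constituents,}
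\end{equation}
counted with multiplicity, and this remains true after any pullback.

Fix $K'\ge10$ and put $R=2K'^{\nu}+1$. At a $K'$-point $x$ we have $\mf_x^R\subset\mf_x\Ac(w)^2$ locally. By \eqref{eq:toug} the deformation of $x$ is trivial over the subspace $\{f\equiv w\bmod\mf_x^R\}$. We always choose $B_w\to S_x$ to contract this subspace. This map is smooth, since $d$ is large.

\begin{lemma}\label{lem:mono}
For a $K'$-point $x$, the local system $\Phi_x$ has exactly one nontrivial constituent $H_x$. Its monodromy group is $\Or(H_x)$, and
\[ (1-C/K')K'^\nu\le\dim H_x\le(R+2)^\nu. \]
If $J$ is a set of $K'$-points of $w$, then on $U_w$ we have $\Hc^{\rm ss}=\bigoplus_{x\in J}H_x\oplus H'$, with monodromy group $\prod_{x\in J}\Or(H_x)\times G'$ for a subgroup $G'\subset\mathrm{GL}(H')$.
\end{lemma}
\begin{proof}
Let $w^\circ$ be the generic point of $\{f\equiv w\bmod\mf_x^R\}$. Its only singular point is $x$. The map $\pi_1(U_{w^\circ})\to\pi_1(U_x)$ is onto, by local acyclicity of smooth maps. So for the first assertions we may study $\Hc$ on $U_{w^\circ}$.

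The discriminant in $B_{w^\circ}$ is irreducible, being the image of the germ at $(w^\circ,x)$ of the smooth variety of pairs (hypersurface, singular point). Its generic member has a single ordinary quadratic point. By purity of the branch locus and the Picard--Lefschetz formula \cite[XV]{SGA7}, the monodromy is generated by conjugates of a single element, which is a reflection or the identity. Let $E$ be the span of the vanishing cycles. The only possible nontrivial constituent is $E/(E\cap E^\perp)$, and its monodromy group is finite or the full orthogonal group \cite[\S4.4]{De}.

Now consider $f=w^\circ+\tau^{2K'-1}P(y/\tau^2)$, where $y$ is the coordinate centered at $x$ and $P$ is the generic polynomial of degree $K'-1$. The generic fiber is smooth. After rescaling $y$ by $\tau^2$, the fiber at $\tau=0$ contains $\{P=0\}$ as a smooth open subset. The specialization map $H^n_c(\{P=0\})\to H^n(X_f)$ respects cup products and Galois actions. So the primitive cohomology of the generic hypersurface of degree $K'-1$ is a subquotient of $\Hc_f$. It is irreducible with full orthogonal monodromy in every characteristic \cite[Theorem 11.4.9]{KS}. This gives the group and the lower bound. For the upper bound, note that the same singularity occurs in degree $R+2$.

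Finally, comparing \eqref{eq:phi} at $w$ and at $w^\circ$ shows that $\pi_1(U_{w^\circ})$ acts unipotently on $\Phi_{x'}$ for $x'\ne x$. By Goursat's lemma the monodromy group of $\Hc^{\rm ss}$ contains $\Or(H_x)$, acting trivially on the other summands.
\end{proof}

\section{Vanishing of cohomology}\label{sec:vanishing}

In this section we prove Theorem \ref{thm:C}. Choose $K'$ large in terms of $\delta$, and then $r''$ large in terms of $\delta$ and $K'$. Put
\[ r'=(R+\nu)r'',\qquad K=(K'+\nu+2)r',\qquad r=\lfloor d/(K+\nu+1)\rfloor. \]
Let $k=\lceil c\mu\rceil$, with $c$ small in terms of $K$, and let $\mathcal V=\Sym^a\Hc\otimes\wedge^b\Hc$. Rescaling the variables contracts $B$ to $g$, and $\mathcal V$ is equivariant. So $H^*(U(g),\mathcal V)=H^*(U_g,\mathcal V)$, and we must show that the latter vanishes below degree $k$.

\subsection*{Step 1: creating $K$-points}
Let $\phi_0=x_0^r$, and for $1\le i\le n$ let $\phi_i$ be a general form of degree $r$ in $x_0,x_i$. Then $\phi_1,\dots,\phi_n$ cut out $r^n$ lines, spanned by points $(1,y)$ with $y$ in a product of sets of size $r$, and $g(1,y)\ne0$. By \eqref{eq:grid},
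\[ g=\sum_{|\alpha|=K}a_\alpha(x)\phi^\alpha \]
with $a_\alpha$ homogeneous. We may add to $\sum a_\alpha T^\alpha$ any term $b(x)(\phi_0T_i-\phi_iT_0)T^\beta$ with $|\beta|=K-1$. Here $\deg b\ge nr$, so $b$ takes arbitrary values at the points $(1,y)$. This lets us prescribe every coefficient of $\sum a_\alpha(1,y)T^\alpha$ except that of $T_0^K$, which is $g(1,y)$. We choose them so that all these forms are smooth.

Let $h$ range over a $k$-dimensional space spanned by monomials of degrees $j\le r/K$ with $j\not\equiv r\pmod p$. Put
\[ \phi^h=(\phi_0+h,\phi_1,\dots,\phi_n),\qquad w_h=\sum a_\alpha(\phi^h)^\alpha\in B. \]
Let $h\ne0$. By the Schwartz--Zippel lemma, $h$ is nonzero on all but a fraction $1/K$ of the lines. On such a line, the restriction $P(x_0)$ of $\phi_0+h$ has the property that $rP-x_0P'$ is nonzero of degree at most $r/K$. So $P$ has at least $r-2r/K-1$ simple nonzero roots. At each of these $\phi^h$ is a system of local coordinates, and $w_h$ has a $K$-point. We obtain $K$-points $z_1,\dots,z_t$ with
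\[ (1-C/K)(d/K)^\nu\le t\le(d/K)^\nu. \]
By \eqref{eq:grid}, $\Pc_d$ surjects onto $\bigoplus\Omega[x]/\mf_{z_j}^{K+1}$, and $\Pc_{d/5}$ surjects onto $\bigoplus\Omega[x]/\mf_{z_j}^{r'}$. By Lemma \ref{lem:lef}, it suffices to prove vanishing on $U_w$ for $w=w_h$, $h\neq 0$.

\subsection*{Step 2: splitting them into $K'$-points}
Apply Lemmas \ref{lem:plant} and \ref{lem:lef} with a grid $\Gamma$ of side $r'$. We are reduced to a point $w'$ having a set $J_0$ of $K'$-points, which is a union of more than $t-k$ copies of $\Gamma$. The other singular points of $w'$ have total $\tau$ at most $d^\nu-(t-k)(K-1)^\nu\le C\mu/K$. In the notation of Lemma \ref{lem:mono}, $\dim H'+|J_0|\le C\mu/K'\le\delta\mu/2$.

It suffices to treat one constituent $\Wc$ of $\mathcal V$ on $U_{w'}$. By Lemma \ref{lem:mono},
\[ \Wc=\bigotimes_{x\in J_0}\Wc_x\otimes\Wc',\qquad \Wc_x\subset\Sym^{a_x}H_x\otimes\wedge^{b_x}H_x,\qquad \sum b_x\ge b-\dim H', \]
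where $\Wc_x$ is an irreducible representation of $\Or(H_x)$ and $\Wc'$ is one of $G'$. If $b_x\ge2$ then $\Wc_x$ is nontrivial. Indeed, an invariant would be an equivariant polynomial map $H_x\to\wedge^{b_x}H_x$, and the stabilizer of a general vector fixes no nonzero element of $\wedge^{b_x}H_x$. So $\Wc_x$ is nontrivial for at least $\delta\mu/2(R+2)^\nu$ points $x$.

Cut each copy of $\Gamma$ into $(R+\nu)^\nu$ grids of side $r''$, and keep the one containing the most such points. This gives a set $J\subset J_0$ with $\Wc_x$ nontrivial for all $x\in J$, and $|J|\ge c_1\mu$. Here $c_1>0$ depends on $\delta$ and $K'$ but not on $K$. Let $\mathfrak g'$ and $\mathfrak g''$ be the ideals of $\Gamma$ and of a chosen subgrid. By \eqref{eq:grid}, Remark \ref{rem:indep} applies to $\mathfrak g'^{K'+1}\mathfrak g''^R$ with $a=K+1$, and to $\mathfrak g''^R$ with $a=r'$. We get surjections
\begin{equation}\label{eq:jets}
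\Pc_d\to\bigoplus_{x\in J}\Omega[x]/\mf_x^R\oplus\bigoplus_{x\in J_0\setminus J}\Omega[x]/\mf_x^{K'+1},\qquad \Pc_{d/5}\to\bigoplus_{x\in J}\Omega[x]/\mf_x^R.
\end{equation}

\subsection*{Step 3: smoothing the unwanted points}
Apply Lemmas \ref{lem:plant} and \ref{lem:lef} to the points of $J_0\setminus J$, with the empty grid and $\mathfrak b=\prod_{x\in J}\mf_x^R$. We are reduced to proving vanishing for $\Wc$ at a point $w''$ with the following properties. The points of $J$ persist, with the same classifying maps. The other singular points have total $\tau$ equal to some $\tau\le C\mu/K+kK'^\nu$. By the order in which we chose the constants, $\tau+k\le|J|$.

\subsection*{Step 4: the K\"unneth formula}
The family over $B_{w''}$ need not be versal at the singular points outside $J$. We make it constant near them, in enough directions, by passing to a cover.

By \eqref{eq:jets} there is a space $E\subset\Pc_{d/5}$ of dimension $\tau+1$ whose nonzero members vanish at no more than $\tau$ points of $J$. Let $Y\subset B_{w''}\times\PP(E)$ be the scheme of pairs $(f,h)$ with $h\in\Ac(f)$ near every singular point outside $J$. It is the zero scheme of $\tau$ sections of $\mathcal O(1)$. Its localized Euler class has degree one over $B_{w''}$, and so splits the map from $\Ql$ to the direct image of the constant sheaf on $Y$. By proper base change and the projection formula, it suffices to prove the following: if $Y'$ is the strict localization of $Y$ at a closed point $(w'',h_0)$, and $U'\subset Y'$ is the preimage of $U_{w''}$, then $H^i(U',\Wc)=0$ for $i<k$.

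Choose a set $J'\subset J$ of $k$ points at which $h_0\ne0$, and lift $h$ to a function from the germ of $\PP(E)$ to $E$. By \eqref{eq:jets} and Nakayama's lemma, there is $h'(f)\in\Pc_{d/5}$, depending regularly on $f\in B_{w''}$, which is a unit at the points of $J'$ and lies in $\Ac(f)$ near those of $J\setminus J'$. Choose $G\subset\Pc_{d/5}$ mapping isomorphically to $\bigoplus_{x\in J'}\Omega[x]/\mf_x^R$. Consider
\[ (f,h,u)\longmapsto\big(f+(hh'(f))^2u,\ h\big),\qquad u\in G, \]
where $f\equiv w''\bmod\mf_x^R$ for all $x\in J'$. This is an \'etale map to $B_{w''}\times\PP(E)$ at $(w'',h_0,0)$. It changes the generators of $\Ac(f)$ by $h$ times elements of the maximal ideal, so the condition $h\in\Ac(f)$ holds before the map if and only if it holds after. It therefore identifies $Y'$ with the strict localization of a product $Y_0\times G$.

By \eqref{eq:toug}, near every singular point outside $J'$ the family of hypersurfaces is pulled back from $Y_0$. At the points of $J'$, the directions in $G$ give all first-order deformations. So $Y'\to Y_0\times\prod_{x\in J'}S_x$ is smooth, and $U'$ is the preimage of $U_0\times\prod_{x\in J'}U_x$ for an open $U_0\subset Y_0$.

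Now compare \eqref{eq:phi} at $w'$ and at $w''$. On each component of $U'$, the constituents of $H'$ and of the $H_x$ with $x\notin J'$ are pulled back from $U_0$. Hence $\Wc$ is a successive extension of pullbacks of sheaves $\mathcal G\boxtimes\big(\boxtimes_{x\in J'}\Wc_x\big)$. By smooth base change and the K\"unneth formula, such a sheaf has cohomology $H^*(U_0,\mathcal G)\otimes\bigotimes_{x\in J'}H^*(U_x,\Wc_x)$. Each of the $k$ groups $H^0(U_x,\Wc_x)$ is zero. This proves Theorem \ref{thm:C}. \qed

\section{Averages of hook characters}\label{sec:dwork}

In this section we pass from Theorem \ref{thm:C} to averages over a fixed field.

\subsection{Hook characters}
Define $o_{a,b}$ by
\begin{equation}\label{eq:hook}
\sum_{a,b\ge0}o_{a,b}\,v^a(-u)^b=\frac1{v-u}\left(\frac{(1-v^2)L(u)}{(1-uv)L(v)}-1\right).
\end{equation}
These are the universal orthogonal characters of the hooks $(a+1,1^b)$ \cite{KT}. For $b\le\mu-2$, $o_{a,b}$ is the character of an irreducible summand of $\Sym^a\otimes\wedge^{b+1}$ of the standard representation of $\Or(\mu)$. Since $L(1/v)=\varepsilon v^{-\mu}L(v)$, the right side of \eqref{eq:hook} is $-\varepsilon u^{\mu-1}/(1-uv)$ plus a polynomial in $u$ of degree at most $\mu-2$. Setting $u=v$ gives
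\begin{equation}\label{eq:pm}
p_m=1_{2\mid m}-\varepsilon\,1_{m\ge\mu,\ 2\mid m-\mu}+\sum_{\substack{a+b+1=m\\ b\le\mu-2}}(-1)^bo_{a,b}.
\end{equation}

\subsection{Counting Frobenius eigenvalues}
Let $U^\circ\subset U$ be the union of the $U(g)$. By Poonen's theorem \cite{Po}, applied to $\PP^n$ and $\PP^{n+1}$, the set $U^\circ(\FF_q)$ has density at least $1-C/q$ in $V_d(\FF_q)$ for large $d$.

\begin{proposition}\label{prop:long}
Given $\delta,\sigma>0$, if $q$ and $d$ are large then $|\EE[1_{U^\circ}\chi]|\le2^{-\mu}$ for $\chi=\varepsilon$, and for $\chi=o_{a,b}$ with $a\le\sigma\mu$ and $\delta\mu\le b\le\mu-2$.
\end{proposition}
\begin{proof}
Here constants may depend on $\delta$ and $\sigma$, but not on $p$. Let $N=\dim V_d$ and $Q=p^r$. By the trace formula, $\sum_{U^\circ(\FF_Q)}\chi=\sum_\gamma n_\gamma\gamma^r$, with the $\gamma$ distinct. Theorem \ref{thm:C}, Poincar\'e duality on the fibers $U(g)$, and Deligne's bounds \cite{De} give $|\gamma|\le p^{N-c\mu}$. So it suffices to show that $\sum|n_\gamma|\le C^\mu$. By \eqref{eq:hook}, we may prove this bound instead for $\chi=Q^{n(a+b)/2}h_ae_b$ with $a,b\le C\mu$. The $\gamma$ are then Weil integers of weight at most $C\mu$, so $\operatorname{ord}_p\gamma\le C\mu$. We adapt Bombieri's method \cite{Bo}.

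First we express the summand by zeta functions. Filter $\PP^{n+1}$ by a flag, with strata $\mathbb A^j$, and put
\[ I_j(f)=\sum_{m\le d^\nu}[u^m]\,Z(\mathrm{Sing}\,X_f\cap\mathbb A^j,u)^{-1}. \]
If $f$ is singular and $j$ is the first stratum meeting $\mathrm{Sing}\,X_f$, the intersection is finite with at most $d^\nu$ points, and $I_j(f)=0$. So $\prod_jI_j=1_U$. We treat the hyperplane section in the same way. Also, $\chi$ is a product of two coefficients of $\big(Z(X_f,u)\prod_{i=0}^n(1-Q^iu)\big)^{\pm1}$.

Each zeta function here is computed by exponential sums of $\sum y_ig_i(x)$ over boundedly many tori, where the $g_i$ have degree at most $d$ in $x$ and are linear in the coefficient vector of $f$. By Dwork's trace formula \cite{Dw}, it is a product of boundedly many factors $\det(1-Q^juA_f)^{\pm1}$ with $|j|\le C$, where
\[ A_f=A(\hat f^{p^{r-1}})\cdots A(\hat f^p)A(\hat f) \]
and $\hat f$ is the Teichm\"uller lift. The matrix $A$ is indexed by monomials $m$ in $x,y$ with $\deg_xm\le d\,|m|$, where $|m|=\deg_ym$. Its $(m,m')$ entry is a form in $\hat f$ of degree $p|m|-|m'|$, with coefficients of valuation at least $(p|m|-|m'|)(p-1)/p^2$.

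So $1_{U^\circ}\chi$ is a signed sum of at most $\mu^C$ terms $Q^j\tr(M_f)$ with $|j|\le C\mu$. Here $M$ is a tensor product of boundedly many symmetric and exterior powers of such matrices. It is indexed by tuples $I$ of multisets of monomials. Its entries satisfy the same two properties, with $|I|$ the total $y$-degree.

Write $M=\sum M_\beta\hat f^\beta$, and sum over $f$ in one of the $2^N$ coordinate tori, of dimension $N'$. The result is $(Q-1)^{N'}\tr(\Psi^r)$, where $\Psi=(M_{p\beta-\beta'})$. By homogeneity, only indices $(\beta,I)$ with $\beta\geq 0$ and $|\beta|=|I|$ contribute. There are at most $Cw^C\mu$ monomials with $|m|=w\geq 1$. So the number of indices with $|I|\le W$ is at most
\[ 2^{N+W}\cdot2^W\prod_{w\ge1}(1-2^{-w})^{-Cw^C\mu}\le C^{\mu+W}. \]
A principal minor of $\Psi$ has valuation at least $\frac14\sum|I|$, summed over its rows. By the Newton polygon, the number of eigenvalues of valuation at most $W$ is at most twice the number of indices with $|I|\le8W$. Taking $W=C\mu$ gives $\sum|n_\gamma|\le C^\mu$.
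\end{proof}

\section{Large deviations for traces}\label{sec:ld}

In this section we bound high moments of short sums of traces. We fix a large $q$ and put $m_0=\lceil100\nu\log_qd\rceil$.

\begin{proposition}\label{prop:ld}
There are $\theta,c_0\in(0,1)$, depending only on $n$, with the following property. For large $d$ there are a set $U^\flat\subset U(\FF_q)$ with $\Pr[f\notin U^\flat]\le q^{-c_0\mu}$, and real functions $\Sigma\ge0$ and $r_m$ on $U^\flat$, such that:
\begin{enumerate}
\item $|p_m|\le\mu^{1-c_0}$ on $U^\flat$ for $m<m_0$;
\item $|p_m-1_{2\mid m}-r_m|\le(1+\Sigma)\mu^{-c_0}$ for $m\ge m_0$, and $\EE[1_{U^\flat}q^\Sigma]\le C$;
\item if $sM\le\theta\mu$, then for all real $c_m$,
\[ \EE\Big[1_{U^\flat}\Big(\sum_{m=m_0}^Mc_mr_m\Big)^{2s}\Big]\le C\Big(2s\sum mc_m^2\Big)^s. \]
\end{enumerate}
\end{proposition}

If distinct points imposed independent conditions on $f$, this would be routine. Dependent sets of points concentrate on subvarieties of low degree, and on these we use Deligne's bounds instead.

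\subsection{Flats}
Let $\kappa$ be a large integer, depending only on $n$. Put $e=\lfloor d/4\kappa\rfloor$ and $\rho_0=\frac14\dim V_e$. For $A\subset\PP=\PP^{n+1}_{\FF_q}$, let $\rho(A)$ be the codimension of $I_A(e)$ in $V_e$, and let $\langle A\rangle$ be the zero set of $I_A(e)$. We call $\langle A\rangle$ a \emph{flat} and $\rho(A)$ its \emph{rank}. The function $\rho$ is submodular.

For a flat $T$, let $Z(T,\Delta)$ be the union of the flats containing $T$ of rank at most $\rho(T)+\Delta$. It is cut out by the Moore determinants $\det(s_i^{q^j})_{0\le i,j\le\Delta}$ with $s_i\in I_T(e)$, which have degree at most $dq^\Delta$. Suppose $P$ is a closed point and $\langle T\cup P\rangle$ has rank $\rho(T)+\Delta$. Then this flat is spanned by $T$ and any irreducible component of $Z(T,\Delta)$ through $P$. By B\'ezout,
\begin{equation}\label{eq:count}
\text{there are at most }(dq^\Delta)^\nu\text{ flats }\langle T\cup P\rangle\text{ of rank }\rho(T)+\Delta.
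\end{equation}

Call a tuple $(P_i)$ of closed points \emph{sparse} if $\sum_{i\in J}\deg P_i\le\kappa\rho(P_J)$ for all $J$, where $P_J=\bigcup_{i\in J}P_i$. Put $\eta_P=1_{P\in X_f}-q^{-\deg P}$.

\begin{lemma}\label{lem:sparse}
Let $Z$ be a flat, and let $f$ be uniform in a coset of $I_Z(d)$. For $P$ ranging over the union of two sparse tuples disjoint from $Z$, the $\eta_P$ are independent with mean zero.
\end{lemma}
\begin{proof}
On sets of geometric points of a sparse tuple, $|A|-\kappa\rho(A)$ is supermodular. Its largest maximizer is Galois stable, so its maximum is $0$. By the Rado--Horn theorem \cite{Hor}, these points can be partitioned into $\kappa$ sets that are independent in degree $e$. Such a set is cut out by forms of degree $e+1$. Multiplying, each geometric point of the union is separated from the others and from $Z$ by a form of degree $2\kappa(e+1)+e\le d$.
\end{proof}

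\subsection{Weights and Betti numbers}
For $f\in U(\FF_q)$, a constructible $A\subset\PP$, and $Q=q^m$, put
\[ t_m(A)=Q^{-n/2}\sum_{x\in A(\FF_Q)}(1_{f(x)=0}-Q^{-1}),\qquad \pi_m(A)=mQ^{-n/2}\sum_{\substack{P\in A\\ \deg P=m}}\eta_P. \]
A proper flat $T$ has at most $CdQ^n$ points over $\FF_Q$, and at most $Cd^2Q^{n-1}$ of them lie on $X_f$. So for disjoint $A_l\subset T$,
\begin{equation}\label{eq:triv}
\sum_l|\pi_m(A_l)|\le Cd^2Q^{n/2-1},\qquad \sum_l|t_m(A_l)-\pi_m(A_l)|\le Cd^2Q^{-1/2}.
\end{equation}
Counting the points of $X_f$ over subfields also gives
\begin{equation}\label{eq:primes}
p_m=\pi_m(\PP)+1_{2\mid m}+O\big(\min(d,\mu Q^{-1/3})\big).
\end{equation}
By \cite{De}, $t_m(A)=\sum n_\alpha\alpha^m$ with $n_\alpha\in\ZZ$ and $|\alpha|\in q^{\ZZ/2}$. Let $N_i(A)=\sum_{|\alpha|=q^{-i/2}}|n_\alpha|$. We call the part of $t_m(A)$ with $|\alpha|=1$ the \emph{defect} of $A$. It is additive in $A$.

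Let $W$ be a difference of two closed subsets of $\PP$ cut out in degrees at most $D$, with $\dim W\le y\le n$, and suppose that $W$ lies on a hypersurface of degree $a\le D$. Then
\begin{equation}\label{eq:betti}
\dim H^j_c(W)\le C\,(a/D)\,D^{\min(\nu,\,\nu+y-j)}.
\end{equation}
To see this, recall that the Gysin map from a general hyperplane section is onto in degrees above $\dim W$. So it suffices to bound the total Betti number of such a closed set in $\mathbb A^k$ by $CaD^{k-1}$. We may take the hypersurface monic in $x_1$ and reduce all equations $g_i$ modulo it, and we may assume that there are boundedly many $g_i$. The Newton polytope of $\sum y_ig_i$ then has volume at most $CaD^{k-1}$. Now apply, on each coordinate torus, the theorem of Wan--Zhang \cite{WZ} that an exponential sum on $\mathbb G_m^k$ has total Betti number at most $2^kk!$ times the volume of its Newton polytope.

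\begin{lemma}\label{lem:weights}
Let $f\in U(\FF_q)$.
\begin{enumerate}
\item If $A$ is a Boolean combination of flats, then $N_i(A)=0$ for $i<0$.
\item If $A$ is a difference of proper flats, then $N_i(A)\le C\rho(A)d^i$.
\item If $A$ is a proper flat, then $N_0(A)\le C\rho(A)^{1-c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Flats are closed under intersection, so we may take $A$ to be a flat. For $g\in I_A(e)\otimes\FF_Q$, the hypersurface $\{f+g=0\}\subset\mathbb A^{n+2}$ meets the hyperplane at infinity in $X_f$, so it has isolated singularities. By the Hooley--Katz bound \cite{Hoo} it has $Q^{n+1}+O_d(Q^{n/2+1})$ points. The average of this number over $g$ is $Q^{n+1}+(Q-1)Q^{n/2}t_m(A)+O(1)$. So $t_m(A)$ is bounded in $m$.

(2) and (3). Put $W=X_f\cap A$ and $y=\dim W\le n-1$. Then
\[ N_i(A)\le\sum_{j\ge n-i}\dim H^j_c(W)+\sum_{j\ge n+2-i}\dim H^j_c(A). \]
The second sum is at most $Cd^{\dim A-1+i}$, which is acceptable because $\rho(A)\ge cd^{\dim A}$. For the first, let $W_1$ be the closure of the $y$-dimensional part of $W$, and let $\Delta$ be its degree. Projecting $W_1$ to a hypersurface in $\PP^{y+1}$ gives $\rho(A)\ge c\min(\Delta,e)d^y$.

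Suppose $\Delta>e$. The set $A$ lies on a hypersurface of degree $a\le\min(e,C\rho(A)^{1/\nu})$. By \eqref{eq:betti} the first sum is at most $Cad^{y+i}$. This gives (2), and it gives (3) because $1/\nu+y/(y+1)<1$.

Suppose $\Delta\le e$. Then $W_1$ is cut out by forms of degree $\Delta$. Applying \eqref{eq:betti} to $W\cap W_1$ and to $W\setminus W_1$ bounds the first sum by $C\Delta d^{y+i}$, which gives (2). Also $W_1$ is a flat contained in $X_f$, so $y\le n/2$ by (1). For $i=0$ the first sum is therefore zero, or equal to $\Delta\le C\rho(A)^{1/2}$.
\end{proof}

\subsection{Removing the defects}
For a flat $T=\langle P\rangle$, let $T^*=T\setminus Z(\emptyset,\rho(T)-1)$ be the set of points spanning $T$. Every flat is a disjoint union of such sets. Given $f\in U(\FF_q)$, start with $Z_0=\emptyset$. If some $T^*\setminus Z_{i-1}$ with $\rho(T)\le2\rho_0$ has nonzero defect, choose such a $T_i$ of least rank and put $Z_i=\langle Z_{i-1}\cup T_i\rangle$. Stop when there is no such $T$, or when $\Sigma=\sum\rho(T_i)$ exceeds $\rho_0$. Call the last flat $Z$ the \emph{core} of $f$.

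If $\Sigma\le\rho_0$, then a Boolean combination of flats has no defect whenever it avoids $Z$ and lies in a flat of rank at most $2\rho_0$. Finite sets have no defect, so each $\rho(T_i)>e$.

\begin{lemma}\label{lem:core}
The forms giving a sequence $\mathbf T=(T_i)$ lie in a union $\Ec_{\mathbf T}\subset V_d(\FF_q)$ of cosets of $I_Z(d)$, and $\sum_{\mathbf T}q^\Sigma\,|\Ec_{\mathbf T}|/|V_d(\FF_q)|\le2$.
\end{lemma}
\begin{proof}
Consider one step, and write $T=T_i$, $Z'=Z_{i-1}$ and $\rho=\rho(T)$. By minimality, the defect $u_m$ of $T^*\setminus Z'$ is that of $T$ minus that of $T\cap Z'$. By Lemma \ref{lem:weights}(3) it involves $k\le C\rho^{1-c}$ numbers $\alpha$.

We argue as in Tur\'an's power sum method. Some $u_m$ with $1\le m\le k$ is nonzero. The part of given weight is Galois stable, so $q^{(n/2+1)m}u_m\in\ZZ$. Put $m_1=\lceil\kappa\rho/2\rceil$. Newton interpolation of $z^{m-m_1}$ at the $\alpha$ writes $u_m$ as a combination of $u_{m_1},\dots,u_{m_1+k-1}$, with coefficients of total size at most $(2m_1+2k)^k$. As $k\log\rho=o(\rho)$, there is an $m\in[\kappa\rho/2,\kappa\rho]$ with $|u_m|\ge q^{-m/10}$. By Lemma \ref{lem:weights}(1), \eqref{eq:betti} and \eqref{eq:triv}, the rest of $\pi_m(T^*\setminus Z')$ is at most $C(dq^\rho)^\nu q^{-m/2}$. So
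\begin{equation}\label{eq:event}
|\pi_m(T^*\setminus Z')|\ge q^{-m/8}\quad\text{for some }m\in[\kappa\rho/2,\kappa\rho].
\end{equation}

The event \eqref{eq:event} makes sense for all $f\in V_d(\FF_q)$, and depends only on $f|_T$. Each point occurring in it is sparse. By Lemma \ref{lem:sparse}, on any coset of $I_{Z'}(d)$ the sum has mean zero and variance at most $Cdmq^{-m}$. So \eqref{eq:event} has conditional probability at most $q^{-\kappa\rho/4}$. Let $\Ec_{\mathbf T}$ be the intersection of these events over all steps. It has density at most $q^{-\kappa\Sigma/4}$, and we sum over $\mathbf T$ using \eqref{eq:count}.
\end{proof}

In particular $\Pr[\Sigma>\rho_0]\le q^{-c\mu}$. When $\Sigma\le\rho_0$, put $r_m=\pi_m(\PP\setminus Z)$. We have
\begin{equation}\label{eq:coresum}
|\pi_m(Z)|\le C\Sigma^{1-c}+C\mu Q^{-1/2},
\end{equation}
and $\Sigma$ is $0$ or greater than $e$. With \eqref{eq:primes}, this proves Proposition \ref{prop:ld}(2).

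\subsection{Expanding the moments}
Fix $\mathbf T$ with $\Sigma\le\rho_0$, and a coset of $I_Z(d)$ in $\Ec_{\mathbf T}$. Norms below are taken on this coset, after multiplying by the indicator that $f$ is smooth and gives $\mathbf T$. By Lemma \ref{lem:core}, uniform bounds for these norms suffice.

Let $X=\sum_{m\le M}c_mr_m=\sum_{P\notin Z}\gamma_P\eta_P$, with $|c_m|\le1$ and $sM\le\kappa\rho_0$. We expand $X^s$ over tuples $(P_1,\dots,P_s)$, and sort these in the manner of Harder and Narasimhan. The function
\[ w(J)=\sum_{i\in J}\deg P_i-\kappa\big(\rho(Z\cup P_J)-\rho(Z)\big) \]
is supermodular, so it has a largest maximizer $I$. Put $T=\langle Z\cup P_I\rangle$. By supermodularity, $I$ is characterized by two conditions:
\begin{enumerate}
\item[(a)] $w(J)\le w(I)$ for all $J\subset I$;
\item[(b)] $\sum_{i\in J}\deg P_i<\kappa(\rho(T\cup P_J)-\rho(T))$ for all nonempty $J$ disjoint from $I$.
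\end{enumerate}
Condition (a) implies $\rho(T)\le2\rho_0$. We get $X^s=\sum_{I,T}A_{I,T}B_{I,T}$, where $A_{I,T}$ is the sum over $(P_i)_{i\in I}$ and $B_{I,T}$ is the sum over the remaining points.

Tuples satisfying (b) are sparse. Let $Y=\sum|\gamma_P|\tilde\eta_P$, where the $\tilde\eta_P$ are independent centered Bernoulli variables of parameter $q^{-\deg P}$. All their moments are nonnegative, so Lemma \ref{lem:sparse} gives $\|B_{I,T}\|_2\le\|Y\|_{2s}^{s-|I|}$. Hence
\begin{equation}\label{eq:expand}
\|X\|_{2s}^s\le\sum_I\|Y\|_{2s}^{s-|I|}\sum_T\|A_{I,T}\|_\infty.
\end{equation}

To bound $A_{I,T}$ we remove condition (a) by inclusion--exclusion. Call $J\subset I$ \emph{closed} if it contains every $i\in I$ with $P_i\in\langle Z\cup P_J\rangle$. The poset of closed $J$ with $w(J)>w(I)$ is empty exactly when (a) holds. Otherwise it is contractible, because intersection with a maximizer of $w$ maps it to itself. So the indicator of (a) is the sum of $(-1)^{|\mathcal C|}$ over the chains $\mathcal C$ in this poset, including the empty chain.

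Refine a chain as follows. Go through its members and then $I$, each time adjoining to $Z$ the point of least index not yet in the span. This gives flats $Z=T'_0\subset\dots\subset T'_\ell=T$, with rank increments $\Delta_l\geq 1$ and $\kappa\sum\Delta_l\le\sum_I\deg P_i$. Call the adjoined indices \emph{markers}.

Now fix the degrees, the flats, the markers, the set of steps belonging to $\mathcal C$, and for each other index the step at which its point enters the span. The tuples with these data form a product set. The $l$-th marker ranges over $T'_l\setminus Z(T'_{l-1},\Delta_l-1)$, and any other point entering at step $l$ ranges over $T'_l\setminus T'_{l-1}$. None of these sets has a defect. By \eqref{eq:count}, \eqref{eq:betti} and \eqref{eq:triv}, the factors contributed to $\sum_T\|A_{I,T}\|_\infty$ by a point of degree $m$ are bounded as follows.
\begin{itemize}
\item A marker contributes at most $|c_m|d^{4\nu}q^{2\nu\Delta_l-m/2}$. This includes the choice of its index and flat, and of whether its step lies in $\mathcal C$.
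\item Any other index contributes at most $|c_m|\beta_m$, where $\beta_m$ is the maximum of $\sum_l|\pi_m(T'_l\setminus T'_{l-1})|$. We have $\beta_m\le d^{4\nu}q^{-m/2}$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:ld}(3)]
Normalize so that $\sum mc_m^2=1$. For $\kappa$ large, the sum of $q^{2\nu\sum\Delta_l}$ over the allowed $(\Delta_l)$ is at most $\prod_Iq^{\deg P_i/4}$. Since $m\ge m_0$, we get $\sum_T\|A_{I,T}\|_\infty\le1$.

The variable $Y$ has variance at most $1+o(1)$, and $|\gamma_P|\le\mu^{-2}$. So its moment generating function is at most $\exp(0.51z^2)$ for $0\le z\le\mu$. Taking $z^2=s/0.51$ gives $\|Y\|_{2s}^{2s}\le Cs^s$. By \eqref{eq:expand}, $\|X\|_{2s}^{2s}\le(1+\|Y\|_{2s})^{2s}\le C(2s)^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ld}(1)]
If $Q\le d$, then trivially $|p_m|\le Cd^n$. Otherwise $d<Q\le d^{100\nu}$. Take $X=r_m$ and $s=\lfloor\kappa\rho_0/m\rfloor$. Multiplication by a general form of degree $e$ vanishing on $T'_{l-1}$ shows that the Hilbert function in degree $2e$ increases by at least $\rho(T'_l\setminus T'_{l-1})$ at step $l$. So
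\[ \sum_l\rho(T'_l\setminus T'_{l-1})\le\dim V_{2e}. \]

This has two consequences. First, $\beta_m\le\mu d^{-1/(3n)}$: use \eqref{eq:triv} if $Q\le d^{2+1/n}$, and Lemma \ref{lem:weights}(2) otherwise. Second, each term of the sum is at least $m$, so $\ell\le2^{\nu+3}s/\kappa$. For $\kappa$ large the markers therefore contribute at most $d^{s/(12n)}$ in all.

The moment generating function at $z=d^{1/2}$ gives $\|Y\|_{2s}\le C\mu d^{-1/2}$. By \eqref{eq:expand}, $\|r_m\|_{2s}\le C\mu d^{-1/(4n)}$. So $|r_m|>\mu d^{-1/(8n)}$ has probability at most $Cd^{-s/(8n)}\le q^{-c\mu}$. Let $U^\flat$ be the set where $\Sigma\le\rho_0$ and none of these events occurs, and apply \eqref{eq:primes} and \eqref{eq:coresum}.
\end{proof}

\section{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}}\label{sec:proof}

In this section we bound the hooks with short legs and assemble the results.

\subsection{Hooks with short legs}
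Let $\phi$ be a smooth function with compact support in $(0,\sigma)$. Let $\omega$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take $\omega$ in a Gevrey class for which the Fourier transform of $e^t\omega(t)$ is $O(\exp(-|\xi|^{1-c_0/2}))$. Put
\[ F_\delta=\frac1\mu\sum_{a,b\ge0}(-1)^b\,\omega\Big(\frac b{\delta\mu}\Big)\,\phi\Big(\frac{a+b+1}\mu\Big)\,o_{a,b}. \]

\begin{proposition}\label{prop:short}
If $\delta$ is small and $q$ is large, both in terms of $\phi$, then $\limsup_{d}\EE|F_\delta|\le C_\phi\,\delta^{1/10}$.
\end{proposition}
\begin{proof}
We use Soundararajan's method \cite{So}, with a contour that depends on the size of the deviation. Constants may depend on $\phi$. Put
\[ v=e^{-(y+ix)/\mu},\qquad z=e^{-(1+i\xi)/(\delta\mu)},\qquad |x|\le\pi\mu,\quad|\xi|\le\pi\delta\mu. \]
By \eqref{eq:hook} with $u=vz$,
\[ F_\delta=\frac1\mu\oint\oint\frac{1-v^2}{(1-z)(1-v^2z)}\frac{L(vz)}{L(v)}\sum_{b\in\ZZ}\omega\Big(\frac b{\delta\mu}\Big)z^{-b}\sum_m\phi\Big(\frac m\mu\Big)v^{-m}\,\frac{dv}{2\pi iv}\,\frac{dz}{2\pi iz}. \]
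The zeros of $L$ lie on the unit circle. So we may let $y\in[1,\mu/10]$ be any function of $(x,\xi)$ that is even in $x$ and has bounded derivatives. Both $|1-z|$ and $|1-v^2z|$ are at least $c/(\delta\mu)$. By Poisson summation, for every $A$,
\begin{equation}\label{eq:contour}
|F_\delta|\le C_A\,\delta^2\iint\left|\frac{L(vz)}{L(v)}\right|\frac{e^{(\sigma+1)y}}{(1+|x|)^A}\,e^{-|\xi|^{1-c_0/2}}\,dx\,d\xi.
\end{equation}
Trivially $|F_\delta|\le e^{C\mu}$, so for large $q$ we may discard the complement of $U^\flat$.

Put $\Lambda=\log(1/\delta)$. For each integer $t$ with $\Lambda\le t\le C\mu$, we use the contour
\[ y=\epsilon t^*,\qquad t^*=t+B\log\big((2+x^2)(2+\xi^2)\big). \]
Here $\epsilon$ is a small constant, $B$ is large in terms of $\epsilon$, and $\delta$ is small in terms of both. Cut the $(x,\xi)$-plane into boxes of size $1\times\delta$, and on each box put $M=\lceil\mu/\min y\rceil$.

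\emph{A short majorant.} Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1/2]$ and vanishing beyond $1$. For $|u|\le e^{-1/M}$, two summations by parts give
\[ \Big|\sum_m(1-\chi(m/M))u^m/m\Big|\le C(1+M|\arg u|)^{-2}. \]
The right side is at most $C/M$ times the sum of the Fej\'er kernel of order $M$ at $\arg u$ and at $\arg u+\pi/M$. Summing over the eigenvalues of $\Theta_f$ gives
\[ \log\left|\frac{L(vz)}{L(v)}\right|\le Cy+\sum_{m\le M}c_mp_m, \]
where
\begin{gather*}
c_m=\chi\Big(\frac mM\Big)\frac{\operatorname{Re}(v^m(1-z^m))}m+\frac CM\big(a_m(v)+a_m(vz)\big),\\
a_m(u)=(1-m/M)\big(\cos(m\arg u)+\cos(m\arg u+\pi m/M)\big).
\end{gather*}
We have $|c_m|\le C((1+|\xi|)/\delta+y)/\mu$. So by Proposition \ref{prop:ld}(1), the terms with $m<m_0$ contribute at most $y+\frac12|\xi|^{1-c_0/2}$ for large $d$.

Write $c_m=c_m'+c_m''$. If $M\ge2\mu/t^2$, we take $c'_m=1/m$ for $\delta\mu<m\le\mu/t^2$; in all other cases $c'_m=0$. We always have $|mc''_m|\le C$. Moreover
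\[ |mc''_m|\le\begin{cases}Cm\big((1+|\xi|)/\delta+y\big)/\mu&\text{if }m\le\delta\mu,\\ Ce^{-m/(\delta\mu)}+Cm(|x|+y)/\mu&\text{if }c'_m\ne0.\end{cases} \]
It follows that $\sum|c''_m|$ and $\sum m(c_m'')^2$ are at most $Ct^*/B$. (When $M<2\mu/t^2$ these sums have an extra term $O(\Lambda)$, but then $t^*\ge t^2$.) The same bounds hold for the first two derivatives in $x$ and $\xi/\delta$.

\emph{Three events.} Suppose that
\begin{enumerate}
\item[(i)] $\Sigma\le t$;
\item[(ii)] $|\sum_{m\geq m_0} c''_mr_m|\le y$ throughout every box;
\item[(iii)] $\sum_{\delta\mu<m\le\mu/t^2}r_m/m\le t-\Lambda/2$.
\end{enumerate}
By Proposition \ref{prop:ld}(2), $\log|L(vz)/L(v)|\le t+Cy+\frac12|\xi|^{1-c_0/2}$. For $\epsilon$ small and $A$ large, \eqref{eq:contour} then gives $|F_\delta|\le C\delta^2e^{1.01t}$.

Condition (i) fails with probability at most $Cq^{-t}$. For (ii), apply Sobolev's inequality on a box and Proposition \ref{prop:ld}(3), with $s=\lfloor\theta\mu/M\rfloor\asymp\epsilon t^*$. Failure on that box has probability at most $(C/(B\epsilon))^s\le e^{-5t^*}$. Summing over boxes gives at most $C\delta^{-1}e^{-5t}\le Ce^{-4t}$.

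For (iii), we have $\sum m(c'_m)^2\le\Lambda$. Take $s=\lfloor(t-\Lambda/2)^2/(2e\Lambda)\rfloor$, which is at most $\theta t^2$. By Proposition \ref{prop:ld}(3), failure has probability at most $C\exp(-(t-\Lambda/2)^2/(2e\Lambda))$. Therefore
\[ \EE[1_{U^\flat}|F_\delta|]\le C\delta^2\Big(e^{1.01\Lambda}+\sum_{t\ge\Lambda}e^{1.01t}\big(e^{-4t}+e^{-(t-\Lambda/2)^2/(2e\Lambda)}\big)\Big)\le C\delta^2e^{1.9\Lambda}, \]
since $1.01/2+1.01^2e/2<1.9$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Constants may depend on $\psi$. Proposition \ref{prop:ld} with $s=1$ shows that, for $|a_m|\le1$ and $0<\theta_1\le\theta$,
\begin{equation}\label{eq:l2}
\limsup_d\Big\|\frac1\mu\sum_{m\le\theta_1\mu}a_mp_m\Big\|_2\le C\theta_1.
\end{equation}
Majorizing by two Fej\'er kernels as above, with $M=\lfloor\theta\mu\rfloor$, we get $\limsup_d\|D_\psi\|_2\le C$. So replacing $\EE[D_\psi]$ by $\EE[1_{U^\circ}D_\psi]$ costs $O(q^{-1/2})$. By Poisson summation,
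\[ D_\psi=\hat\psi(0)+\frac2\mu\sum_{m\ge1}\hat\psi(m/\mu)\,p_m. \]
Cut $\hat\psi$ off smoothly to get a function $\phi$, supported in $(0,\infty)$, which equals $\hat\psi$ on $[\theta_1,\infty)$. By \eqref{eq:l2}, replacing $\hat\psi$ by $\phi$ in the sum costs $O(\theta_1)$.

Now substitute \eqref{eq:pm}. The term $1_{2\mid m}$ contributes $\frac12\psi(0)+O(\theta_1+q^{-1})$. Split the hooks using $\omega(b/(\delta\mu))$. For large $q$, the term involving $\varepsilon$ and the hooks weighted by $1-\omega$ contribute $o(1)$, by Proposition \ref{prop:long}. What remains is $2F_\delta$. So for all $q$ large in terms of $\phi$ and $\delta$,
\[ \limsup_d\big|\EE[D_\psi]-\hat\psi(0)-\tfrac12\psi(0)\big|\le C(\theta_1+q^{-1/2})+C_\phi\delta^{1/10}. \]
Let $q\to\infty$, then $\delta\to0$, then $\theta_1\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Choose $\psi\ge0$ as in Theorem \ref{thm:A}, with $\psi(0)=1$ and $\int\psi\le\eta/8$. Since $\rk\le D_\psi$, we have $\EE[\rk]\le\frac12+\eta/4$ for $q$ large and $d$ large in terms of $q$. By Proposition \ref{prop:long} for $\varepsilon$, the probability that $\rk$ is odd is within $\eta/4$ of $\frac12$. Finally,
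\[ \EE[\rk]\ge\Pr[\rk\text{ odd}]+2\Pr[\rk\ge2], \]
so $\Pr[\rk\ge2]\le\eta/4$. The three estimates follow.
\end{proof}

\end{document}
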